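\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\p}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title{Positive Ricci curvature on toric and log Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Yau's theorem, a projective manifold has a K\"ahler metric of positive
Ricci curvature exactly when it is Fano. We prove that every smooth
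projective toric variety, Fano or not, has a torus invariant Riemannian
metric of positive Ricci curvature. Following M.~Abreu, we read labels on
the moment polytope as cone angles. A suitable labeling gives a conical
K\"ahler metric of positive Ricci curvature, and we show that its
singularities can be removed, outside the K\"ahler category, while keeping
any strict lower Ricci bound.

The smoothing needs no symmetry, and gives positive Ricci curvature on every
log Fano manifold with simple normal crossing boundary. The same labelings
give positive Ricci curvature on the moment-angle manifold of every simple
polytope.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

There are two natural ways of asking whether a projective manifold $X$ has
positive Ricci curvature, according to whether or not the metric is required
to be K\"ahler.

The K\"ahler question was answered by Yau~\cite{Yau}: such a metric exists if
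and only if $c_1(X)>0$. This is very restrictive. In each dimension it holds
for only finitely many toric manifolds.

The Riemannian question is part of the open problem of deciding which simply
connected closed manifolds have positive Ricci curvature, and toric manifolds
are a basic test case. They all have invariant metrics of positive scalar
curvature (see~\cite{Wie}). In real dimension four they have positive Ricci
curvature by work of Sha--Yang~\cite{ShYa} (see also Perelman~\cite{Per}), and
Bazaikin--Matvienko~\cite{BaM1} made the metrics invariant. Corro and
Galaz-Garc\'{\i}a~\cite{CoGa} extended this to torus actions of cohomogeneity
two. For toric manifolds of higher dimension, the results we know of cover
Fano manifolds, iterated bundles~\cite{Nash} and certain connected
sums~\cite{Bur,ReWr}. The parallel question for moment-angle manifolds goes
back to Bazaikin--Matvienko~\cite{BaM2}, who treated some particular
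polytopes. In this paper we answer both questions in all dimensions.

Our starting point is Abreu's description~\cite{Abr} of toric K\"ahler metrics
by potentials on a labeled polytope. A label $m$ on a facet produces a cone
angle $2\pi/m$ along the corresponding divisor, and changing the labels does
not change the underlying complex variety. It does change the class of the
Ricci form, and every polytope can be labeled so that this class is positive
(compare Legendre~\cite{Leg}). Thus every projective toric manifold has a
\emph{conical} K\"ahler metric of positive Ricci curvature. The difficulty is
to remove the cone singularities.

K\"ahler smoothings that keep the lower Ricci bound were constructed by
Chen--Donaldson--Sun~\cite{CDS}, Tian~\cite{Tian} and Shen~\cite{Shen}, under
positivity assumptions on the divisor. For arbitrary simple normal crossing
divisors, Datar~\cite{Dat} obtained smoothings with some uniform lower bound,
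possibly very negative. Such a loss cannot be avoided among K\"ahler metrics,
because $X$ need not be Fano. Our first result says that it can be avoided
among Hermitian metrics. Throughout, $\Ric$ refers to the Levi-Civita
connection, and ``conical'' is meant in the sense of
Definition~\ref{def:conical}.

\begin{theorem} \label{thm1}
Let $X$ be a compact complex manifold and $D=D_1+\dots+D_d$ a simple normal
crossing divisor. Let $g$ be a conical K\"ahler metric with angles
$2\pi\beta_j\in(0,2\pi)$ along the $D_j$, and suppose that
$\Ric(g)>\kappa g$ on $X\setminus D$ for some $\kappa\in\R$. Then there are
smooth Hermitian metrics $\tilde g_\ep$ on $X$ with
$$
\Ric(\tilde g_\ep)>\kappa\,\tilde g_\ep\,,
$$
converging smoothly to $g$ on compact subsets of $X\setminus D$ as $\ep\to0$.
They can be chosen invariant under any given compact group $\Gamma$ of
biholomorphisms that preserves $g$ and each $D_j$.
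\end{theorem}

The proof first lets each label decrease slowly to $1$ as one approaches the
divisor. This creates large positive curvature in the normal directions, and
errors in all directions. A conformal factor then trades part of the former
for control of the latter. Conformal changes were used to spread positive
Ricci curvature by Aubin~\cite{Aub} and Ehrlich~\cite{Ehr}. A related removal
of edge singularities, for explicit metrics in dimension four, appears in work
of Zhou~\cite{Zhou}.

The next two results are the toric applications.

\begin{theorem} \label{thm2}
Every smooth projective toric variety of complex dimension $n\geq1$ has a
$\T^n$-invariant Hermitian metric of positive Ricci curvature. In particular,
every compact symplectic toric manifold has an invariant metric of positive
Ricci curvature.
\end{theorem}

Let $P=\{x:\ell_j(x)\geq0,\ j=1,\dots,d\}$ be a simple polytope of dimension
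$n\geq1$ with $d$ facets, not necessarily rational. Its {\bf moment-angle
manifold} is the closed $(d+n)$-dimensional manifold
\begin{equation} \label{eq:ZP}
Z_P=\left\{(x,z)\in P\times\C^d:\ |z_j|^2=2\ell_j(x),\ j=1,\dots,d\right\},
\end{equation}
with $\T^d$ acting on the second factor.

\begin{theorem} \label{thm3}
For every simple polytope $P$, the manifold $Z_P$ has a $\T^d$-invariant
metric of positive Ricci curvature.
\end{theorem}

These manifolds can have arbitrary torsion in their homology~\cite{BoMe}.
Theorem~\ref{thm3} is easier than Theorem~\ref{thm2}, since no smoothing is
required. It combines the choice of labels with the bundle construction of
Gilkey--Park--Tuschmann~\cite{GPT}.

Since Theorem~\ref{thm1} assumes no symmetry, it also extends the Riemannian
content of Yau's theorem well beyond the toric case.

\begin{theorem} \label{thm4}
Let $X$ be a compact K\"ahler manifold. Suppose that
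$c_1(X)-\sum_j(1-\beta_j)[D_j]$ is a K\"ahler class, for some simple normal
crossing divisor $\sum_jD_j$ and some $\beta_j\in(0,1)$. Then $X$ has a smooth
Hermitian metric of positive Ricci curvature.
\end{theorem}

\begin{corollary} \label{cor1}
The following manifolds have metrics of positive Ricci curvature:
\begin{itemize}
\item[(i)] projective manifolds $X$ with a reduced simple normal crossing
divisor $D$ that supports an effective ample divisor and has $-(K_X+D)$ nef,
for example all Bott--Samelson varieties;
\item[(ii)] the blow-up of a projective toric manifold along a smooth
hypersurface $Y$ of a toric divisor $D_1$, where $Y$ is transverse to the
orbits of the complex torus in $D_1$;
\item[(iii)] $X\#\,k\,\ov{\mathbb{CP}}{}^n$, for every projective toric
manifold $X$ of dimension $n\geq2$ and every $k\geq0$.
\end{itemize}
\end{corollary}

We do not settle the question for general quasitoric manifolds, or for log
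Fano pairs whose boundary has worse singularities than normal crossings.

Section~\ref{sec:conical} discusses conical metrics and the choice of labels.
Theorem~\ref{thm1} is proved in Section~\ref{sec:smooth},
Theorems~\ref{thm2} and~\ref{thm3} in Section~\ref{sec:toric}, and
Theorem~\ref{thm4} and its corollary in Section~\ref{sec:logfano}.

\section{Conical K\"ahler metrics} \label{sec:conical}

In this section we define the singular metrics to be smoothed, and show how
labeled polytopes provide examples with positive Ricci curvature.

\subsection{Preliminaries on cone singularities} \label{ssec:prelim}

Let $X$, $D$ and $\beta_1,\dots,\beta_d$ be as in Theorem~\ref{thm1}, and let
$n=\dim_\C X$. An {\bf adapted chart} is a holomorphic chart, defined near a
closed polydisc, in which each $D_j$ is either absent or a coordinate
hyperplane. We call $z_j$ the coordinate that defines $D_j$. The remaining
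coordinates $z_k$ are given indices outside $\{1,\dots,d\}$, and for them we
put $\beta_k=1$. Set
$$
\vt_k=|z_k|^{\beta_k-1}dz_k\,.
$$
Then $|\vt_k|^2$ is the flat cone of angle $2\pi\beta_k$.

\begin{defn} \label{def:conical}
A smooth K\"ahler metric $g$ on $X\setminus D$ is {\bf conical} if $X$ is
covered by adapted charts in which
\begin{itemize}
\item[(1)] $g=\sum g_{k\bar l}\,\vt_k\ov{\vt}_l$, where $(g_{k\bar l})$ extends
across $D$ as a H\"older continuous, positive definite matrix;
\item[(2)] the coefficients of the Ricci form with respect to
$\vt_k\wedge\ov{\vt}_l$ extend across $D$ as H\"older continuous functions.
\end{itemize}
\end{defn}

The H\"older exponent $\alpha\in(0,1)$ is arbitrary. It therefore makes no
difference whether one uses the cone distance or the Euclidean distance in
$z$. We use the latter.

\begin{lem} \label{lem:cross}
If $g$ is conical and $l\neq j$, then $g_{j\bar l}=0$ on $D_j$. Hence
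$|g_{j\bar l}|\leq C|z_j|^\alpha$.
\end{lem}

\begin{proof}
By continuity it suffices to consider a point $q\in D_j$ lying on no other
component. Dilate $z_j$ by $\lambda^{1/\beta_j}$ and each other $z_k-z_k(q)$
by $\lambda$, and divide the K\"ahler form by $\lambda^2$. As $\lambda\to0$ we
obtain, locally uniformly on $\{z_j\neq0\}$, a multiple of
$\sum g_{k\bar l}(q)\vt_k\wedge\ov{\vt}_l$ in which every $\vt_k$ with
$k\neq j$ has become a constant multiple of $dz_k$. This limit is closed.
Since $\beta_j\neq1$, the form $d\vt_j$ is a nowhere vanishing multiple of
$d\bar z_j\wedge dz_j$. The coefficient of
$d\bar z_j\wedge dz_j\wedge d\bar z_l$ in the exterior derivative now gives
$g_{j\bar l}(q)=0$.
\end{proof}

\begin{rem} \label{rem:orb}
Suppose that $\beta_j=1/m_j$ with integers $m_j\geq2$, and give $X$ the
orbifold charts $z_j=\zeta_j^{m_j}$. Then every orbifold K\"ahler metric is
conical. Indeed, $d\zeta_j$ is a constant times a power of
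$\zeta_j/|\zeta_j|$ times $\vt_j$. In a smooth invariant $(1,1)$-form these
phases cancel in the diagonal terms. The other terms containing $d\zeta_j$ or
$d\bar\zeta_j$ vanish on $\{\zeta_j=0\}$, by invariance. The coefficients with
respect to $\vt_k\wedge\ov{\vt}_l$ are therefore Lipschitz in $\zeta$, and so
H\"older in $z$. This applies to both the K\"ahler form and the Ricci form.
\end{rem}

\subsection{Monotone labeled polytopes} \label{ssec:labels}

Let $P\subset(\R^n)^\ast$ be a rational simple polytope, with primitive inward
normals $\mu_j$ and positive integer labels $m_j$. Write it as
$\{\ell_j\geq0\}$, where $\ell_j$ is affine with linear part $m_j\mu_j$. Let
$K$ be the kernel of the map $\T^d\to\T^n$ induced by $e_j\mapsto m_j\mu_j$.
By Lerman--Tolman~\cite{LeTo}, $K$ acts locally freely on $Z_P$, and
$M_P=Z_P/K$ is a K\"ahler toric orbifold whose underlying complex variety is
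the toric variety of $P$. If $P$ is a Delzant polytope, this variety is smooth
and the orbifold charts are those of Remark~\ref{rem:orb}.

Theorems 1 and 2 of~\cite{Abr}, the first of which extends a formula of
Guillemin~\cite{Gui}, describe the K\"ahler form $\om_P$ over the interior of
$P$. There are action-angle coordinates $(x,\theta)$ in which
$\om_P=dx\wedge d\theta$ and the functions $\p\phi/\p x+i\theta$ are
holomorphic coordinates, where
\begin{equation} \label{eq:abreu}
\phi=\frac12\sum_j\ell_j\log\ell_j\,,\qquad
\det\Hess\phi=\Big(\delta\prod_j\ell_j\Big)^{-1},
\end{equation}
and $\delta$ is smooth and positive on all of $P$. We call the labeled
polytope {\bf monotone} if $\ell_j(0)=1$ for every $j$. The following two
facts are well known (compare~\cite{Leg}).

\begin{lem} \label{lem:labels}
After an arbitrarily small perturbation of its facets, a translation and a
dilation, every simple polytope has a monotone labeling with all $m_j\geq2$.
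If its normals are rational, they need not be changed.
\end{lem}

\begin{proof}
Translate and perturb so that $P=\{\langle x,\mu_j\rangle+q_j\geq0\}$, with
$\mu_j\in\Z^n$ primitive and $q_j$ positive and rational. Choose $N$ such that
all $m_j=N/q_j$ are integers greater than $1$. Then
$N^{-1}P=\{1+m_j\langle x,\mu_j\rangle\geq0\}$.
\end{proof}

\begin{prop} \label{prop:fano}
If $P$ is monotone, then $M_P$ has a $\T^n$-invariant orbifold K\"ahler metric
of positive Ricci curvature.
\end{prop}

\begin{proof}
In the holomorphic coordinates above, $\om_P=2i\p\ov{\p}f$ and
$\Ric(\om_P)=i\p\ov{\p}\log\det\Hess\phi$, where $f$ is the Legendre transform
of $\phi$. Since $\ell_j(0)=1$,
$$
f=\langle x,\p\phi/\p x\rangle-\phi=\frac12\sum_j(\ell_j-1-\log\ell_j)\,.
$$
By~(\ref{eq:abreu}) the logarithmic terms cancel, and
$$
\Ric(\om_P)-\om_P=-i\p\ov{\p}\Big(\log\delta+\sum_j\ell_j\Big).
$$
The function in parentheses is smooth on $M_P$, so $\om_P$ lies in the class
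of the Ricci form. Yau's theorem holds on orbifolds
(see~\cite[\S6.5]{Joy}), and gives a unique K\"ahler form $\om\in[\om_P]$ with
$\Ric(\om)=\om_P$. It is invariant by uniqueness.
\end{proof}

\section{Smoothing conical metrics} \label{sec:smooth}

In this section we prove Theorem~\ref{thm1}. We first smooth a two-dimensional
cone, then transplant the result to $X$, and finally correct the errors by a
conformal change.

Fix finitely many charts as in Definition~\ref{def:conical} whose half-size
polydiscs cover $X$, and a common H\"older exponent $\alpha$. Fix $a>0$ with
\begin{equation} \label{eq:a}
4a\leq\min\Big\{\frac14\,,\ \frac\alpha2\,,\
\frac12\Big(\frac1{\beta_j}-1\Big)\Big\},\qquad j=1,\dots,d\,.
\end{equation}
The letters $c$ and $C$ denote positive constants independent of the point and
of the small parameter $\ep>0$. The symbol $\asymp$ means comparable up to
such constants.

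Let $s_j$ be a defining section of $D_j$, and $|s_j|$ its length for a smooth
Hermitian metric. By averaging $\log|s_j|$ we may assume that $|s_j|$ is
$\Gamma$-invariant. Put $b_j=a\beta_j/2$ and
$$
r_j=|s_j|^{\beta_j},\quad t_j=\frac{|s_j|^2}{\ep^{2/\beta_j}},\quad
R_j=\ep(1+t_j)^{\beta_j/2},\quad
\eta_j=\Big(\frac{\ep}{R_j}\Big)^a=(1+t_j)^{-b_j}.
$$
Thus $R_j$ is smooth on $X$ and $R_j\asymp r_j+\ep$. We also write
$$
r=\min_jr_j\,,\qquad R=\min_jR_j\,,\qquad\eta=(\ep/R)^a\,.
$$

\subsection{Smoothing a two-dimensional cone} \label{ssec:2d}

Define $u_j=U_j(t_j)$, where
$$
U_j(t)=\exp\Big(-\frac{1-\beta_j}{2}\int_t^\infty(1+y)^{-b_j}\,\frac{dy}{y}\Big).
$$
Then $0\leq1-u_j\leq C\eta_j$. Moreover, the function
\begin{equation} \label{eq:W}
W_j(t)=U_j(t)^2\,(1+1/t)^{1-\beta_j}
\end{equation}
is smooth and positive on $[0,\infty)$, tends to $1$ at infinity, and has
$(1+t)^kW_j^{(k)}$ bounded for every $k$.

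Consider the model case in which $X$ is replaced by $\C$ and $|s_j|$ is a
constant multiple of $|z_j|$. Let
$$
N_j=A_j\,u_j^2\,|\vt_j|^2\,,
$$
where this multiple and $A_j$ range over a compact subset of $(0,\infty)$.

\begin{lem} \label{lem:2d}
The metric $N_j$ is smooth on $\C$, and
$N_j\asymp R_j^{2-2/\beta_j}|dz_j|^2$. With respect to this metric,
$$
\Ric(N_j)\geq c\,\eta_jR_j^{-2}N_j\,,\qquad
\Delta R_j^a\geq cR_j^{a-2}\,,\qquad
R_j^{-1}|dR_j^a|+|\Hess R_j^a|\leq CR_j^{a-2}\,.
$$
\end{lem}

\begin{proof}
We drop the index $j$. The metric is a constant times
$W(t)R^{2-2/\beta}|dz|^2$, which gives the first assertion. With
$z=e^{\sigma+i\theta}$ we have $N=H(d\sigma^2+d\theta^2)$, where
$H\asymp R^2t/(1+t)$. In the action coordinate $x$ defined by $dx=H\,d\sigma$,
$$
N=\frac{dx^2}{H}+H\,d\theta^2\,,\qquad
\frac12\frac{dH}{dx}=\frac12\frac{d\log H}{d\sigma}
=\beta+(1-\beta)(1+t)^{-b}\,.
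$$
A constant label $m$ corresponds to $H=2x/m$, so here the label moves from $1$
at the origin to $1/\beta$ at infinity. The Gauss curvature is
$$
-\frac12\frac{d^2H}{dx^2}=\frac{2b(1-\beta)\,t\,(1+t)^{-b-1}}{H}
\asymp\eta R^{-2}\,.
$$
Next, up to a constant factor $R^a=(|z|^2+\tau)^b$ for some $\tau>0$, and
$$
\p_z\p_{\bar z}(|z|^2+\tau)^b=b\,(\tau+b|z|^2)(|z|^2+\tau)^{b-2}
\geq b^2(|z|^2+\tau)^{b-1}\,.
$$
This gives the bound on the Laplacian. Finally, near a point $z_0$ use the
coordinate $(z-z_0)/R(z_0)^{1/\beta}$. On a disc of fixed size the metric
$N/R(z_0)^2$ is uniformly positive, and both it and $R/R(z_0)$ have bounded
derivatives of every order. The last estimate follows.
\end{proof}

\subsection{Local product models} \label{ssec:models}

Let $p\in X$ satisfy $R(p)\leq R_\ast$, where $R_\ast$ is a small constant.
Choose one of our charts whose half-size polydisc contains $p$. For the
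coordinates that define no component of $D$, put $R_k=u_k=1$. Introduce the
rescaled coordinates and the box
$$
\xi_k=\frac{R_k(p)^{1-1/\beta_k}}{R(p)}\,\big(z_k-z_k(p)\big)\,,\qquad
B_p=\{|\xi_k|<c_0\ \text{for all}\ k\}\,,
$$
with $c_0$ a small constant. On $B_p$ we have $R_k\asymp R_k(p)$, and so
\begin{equation} \label{eq:ref}
e_\ep:=\sum_kR_k^{2-2/\beta_k}|dz_k|^2\asymp R(p)^2|d\xi|^2\,.
\end{equation}
In estimates on $B_p$, the letters $R$ and $\eta$ stand for their values at
$p$. We write $T=O_k(\lambda)$ if the components of $T$ in the
$\xi$-coordinates are bounded by $C\lambda$ in $C^k$. \emph{Metrics and their
differences are first divided by $R^2$.} We write $O_\infty$ if this holds for
each $k$.

The components of $D$ that matter at $p$ are those indexed by
$$
J=\{j\in\{1,\dots,d\}:\ R_j(p)\leq R^{1/2}\}\,.
$$
This set contains an index with $R_j(p)=R$. If $R_\ast$ is small, each $D_j$
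with $j\in J$ is a coordinate hyperplane of the chart. For $j\in J$, let
$\hat R_j$ and $\hat u_j$ be the functions of $z_j$ obtained from $R_j$ and
$u_j$ by freezing the smooth positive function $|s_j|/|z_j|$ at $p$.

Any fixed smooth function equals its value at $p$ up to $O_\infty(R)$. Since
$$
\log U_j(te^y)-\log U_j(t)=\frac{1-\beta_j}{2}\int_0^y(1+te^{y'})^{-b_j}dy'\,,
$$
we obtain
\begin{equation} \label{eq:inJ}
R_j/\hat R_j=1+O_\infty(R)\,,\qquad u_j/\hat u_j=1+O_\infty(\eta R)
\qquad(j\in J).
\end{equation}
If $j\notin J$, then $R_j(p)>R^{1/2}\geq\ep^{1/2}$. When $D_j$ meets the chart
this gives $|z_j(p)|\asymp R_j(p)^{1/\beta_j}$ and
$z_j/z_j(p)=1+O_\infty(R^{1/2})$. In all cases, for $j\notin J$,
\begin{equation} \label{eq:notJ}
\frac{R_j}{R_j(p)}=1+O_\infty(R^{1/2})\,,\quad
u_j=u_j(p)+O_\infty(\eta R^{1/2})\,,\quad 1-u_j(p)\leq C\ep^{a/2}.
\end{equation}

Our model for $g$ on $B_p$ is the flat product metric
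$$
h_p=\sum_{j\in J}g_{j\bar j}(p)\,|\vt_j|^2
+\sum_{k,l\notin J}g_{k\bar l}(p)\,\vt_k(p)\,\ov{\vt_l(p)}\,,
$$
where $\vt_k(p)$ is the constant form $|z_k(p)|^{\beta_k-1}dz_k$.

\begin{lem} \label{lem:model}
On $B_p\setminus D$ we have $|g-h_p|\leq CR^{4a}h_p$ as quadratic forms. If
$r(p)\geq\ep$, then $B_p$ misses $D$, $h_p\asymp e_\ep$, and
$g-h_p=O_2(R^{4a})$.
\end{lem}

\begin{proof}
On $B_p$ the coefficients $g_{k\bar l}$ vary by at most $CR^\alpha$. By
Lemma~\ref{lem:cross}, the off-diagonal ones with an index in $J$ are at most
$CR^{\alpha/2}$. For $k\notin J$ we have
$\vt_k=(1+O_\infty(R^{1/2}))\vt_k(p)$. This proves the first claim.

Now let $r(p)\geq\ep$. Then $|z_j(p)|\asymp R_j(p)^{1/\beta_j}$ for every
component in the chart. For small $c_0$, a fixed large multiple of $B_p$
therefore misses $D$, and $h_p\asymp e_\ep$ on it. There we may use the
coordinates
$$
\zeta_k=\frac{z_k^{\beta_k}-z_k(p)^{\beta_k}}{\beta_kR}\,.
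$$
The change from $\xi$ to $\zeta$ and its inverse have bounded derivatives. Let
$g^0$ be the metric with constant coefficients in $\zeta$ that agrees with $g$
at $p$. Since $R\,d\zeta_k$ is a phase times $\vt_k$, the observations of the
first paragraph give $g^0-h_p=O_\infty(R^{4a})$.

The coefficients of $R^{-2}g$ in $\zeta$ are the $g_{k\bar l}$ multiplied by
these phases, which cancel when $k=l$. The phase associated with $D_j$ has
gradient at most $CR/R_j$. It multiplies a coefficient of size at most
$CR_j^\alpha$, and $R_j^\alpha R/R_j\leq CR^\alpha$. Hence $R^{-2}(g-g^0)$ has
$C^\alpha$ norm at most $CR^\alpha$. Its associated $(1,1)$-form is closed, so
on a smaller ball it equals $i\p\ov{\p}v$ with
$\|v\|_{C^{2,\alpha}}\leq CR^\alpha$.

Let $L=\log(\det g/\det g^0)$. Then $\|L\|_{C^\alpha}\leq CR^\alpha$. The form
$-i\p\ov{\p}L$ is the Ricci form, which has $C^\alpha$ norm at most $CR^2$ in
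$\zeta$, by Definition~\ref{def:conical}(2). Interior Schauder estimates give
$\|L\|_{C^{2,\alpha}}\leq CR^\alpha$. Differentiating the definition of $L$
gives, for each first derivative of $v$, a uniformly elliptic linear equation.
Its coefficients are those of $(R^{-2}g)^{-1}$, and its right-hand side is a
first derivative of $L$. Two more applications of the Schauder estimates give
$\|v\|_{C^{4,\alpha}(B_p)}\leq CR^\alpha$. Thus $g-g^0=O_2(R^\alpha)$.
\end{proof}

\subsection{The approximate metric} \label{ssec:approx}

We want to multiply lengths normal to $D_j$ by $u_j$. In an adapted chart
write $\p_k=\p/\p z_k$. Let $V_k=z_k\p_k$ if $z_k$ defines a component of $D$,
and $V_k=\p_k$ otherwise. These fields generate the holomorphic vector fields
tangent to $D$. There are smooth, $\Gamma$-invariant, complex linear
endomorphisms $\Pi_j$ of $TX$ such that in every adapted chart
\begin{equation} \label{eq:Pi}
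\Pi_j=dz_j\otimes\p_j+L_j\,,\qquad
L_j=\sum_{k,l}f^j_{kl}\,dz_l\otimes V_k\,,
\end{equation}
where the $f^j_{kl}$ are smooth, and vanish on $D_j$ when $k\neq j$ and
$l\neq j$. The term $dz_j\otimes\p_j$ is omitted if $D_j$ misses the chart.

Indeed, two adapted charts are related by $z_k'=e^{\varphi_k}z_k$ for the
coordinates defining $D$. By the chain rule, $dz_j'\otimes\p_j'$ then has the
form~(\ref{eq:Pi}). That form is preserved by convex combinations, so we may
patch with a partition of unity and average over $\Gamma$.

On $X\setminus D$ define the $\Gamma$-invariant tensors
$$
S=I-\sum_{j=1}^d(1-u_j)\Pi_j\,,\qquad g'=g(S\,\cdot\,,S\,\cdot\,)\,.
$$
On $B_p$ let $S_p$ be the block diagonal endomorphism that multiplies $\p_j$
by $\hat u_j$ for $j\in J$, and that acts on the span of the other $\p_k$ by
the corresponding block of the constant matrix $S(p)$. Put
\begin{equation} \label{eq:hp'}
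h_p'=h_p(S_p\,\cdot\,,S_p\,\cdot\,)
=\sum_{j\in J}N_j+(\text{a constant form in the other coordinates})\,,
\end{equation}
where $N_j=g_{j\bar j}(p)\,\hat u_j^2\,|\vt_j|^2$ is as in
Lemma~\ref{lem:2d}.

\begin{lem} \label{lem:g'}
If $R_\ast$ and $\ep$ are small, then $h_p'$ is a smooth metric on $B_p$, with
$h_p'\asymp e_\ep$ and $h_p'=O_\infty(1)$. On $B_p\setminus D$ we have
$g'-h_p'=O_0(R^{4a})$. If $r(p)\geq\ep$, then in addition
$$
h_p'-h_p=O_2(\eta)\,,\qquad (g'-g)-(h_p'-h_p)=O_2(\eta R^{4a})\,.
$$
\end{lem}

\begin{proof}
In the $\xi$-coordinates, the $(k,l)$ entry of $L_j$ is
$$
f^j_{kl}\;R_l(p)^{1/\beta_l-1}\,v_k\,,
$$
where $v_k=z_kR_k(p)^{1-1/\beta_k}$ if $z_k$ defines a component of $D$, and
$v_k=1$ otherwise. In the first case $|v_k|\leq CR_k$ and
$v_k-v_k(p)=R\xi_k$. Hence all entries are bounded, and constant up to
$O_\infty(R)$. By~(\ref{eq:a}), an entry is $O_\infty(R^{4a})$ if $k\in J$ or
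$l\in J$. If $j\in J$, the other entries are also $O_\infty(R^{4a})$, because
their coefficients vanish on $D_j$.

Together with~(\ref{eq:notJ}), this shows that the constant block of $S_p$ is
close to the identity. The assertions about $h_p'$ then follow
from~(\ref{eq:W}) and Lemma~\ref{lem:2d}.

Next we claim that, for every vector $Y$ tangent to $B_p\setminus D$,
$$
|(S-S_p)Y|_{h_p}\leq CR^{4a}\,|Y|_{e_\ep}\,.
$$
For the components along $\p_k$ with $k\notin J$, the two norms are
comparable, and the claim follows from the bounds above and~(\ref{eq:notJ}).
For $k\in J$, the terms coming from the $L_j$ are bounded multiples of
$|Y|_{e_\ep}V_k$, and $|V_k|_{h_p}\leq Cr_k\leq CR^{1/2}$. The remaining term
$(u_k-\hat u_k)\,dz_k(Y)\,\p_k$ is controlled by~(\ref{eq:inJ}). This proves
the claim. With the first part of Lemma~\ref{lem:model}, it gives
$g'-h_p'=O_0(R^{4a})$.

If $r(p)\geq\ep$, then all the functions $1-u_j$ and $1-\hat u_j$ are
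$O_2(\eta)$. The same bounds now give $S_p-I=O_2(\eta)$ and
$S-S_p=O_2(\eta R^{4a})$. The last two estimates follow from these, the second
part of Lemma~\ref{lem:model}, the identity
$$
g'-g=g\big((S-I)\,\cdot\,,S\,\cdot\,\big)+g\big(\,\cdot\,,(S-I)\,\cdot\,\big)
$$
and the corresponding identity for $h_p'-h_p$.
\end{proof}

The tensor $g'$ need not be smooth across $D$, so we replace it there by an
average of its models. The size of the resulting errors is measured by
$$
E=\eta R^{2a-2}=\ep^aR^{a-2}\,.
$$

\begin{prop} \label{prop:approx}
For small $\ep$ there is a smooth $\Gamma$-invariant Hermitian metric $g_\ep$
on $X$, equal to $g'$ on $\{r\geq3\ep\}$, with the following properties at
every point $p$ with $R(p)\leq R_\ast$:
\begin{itemize}
\item[(i)] the $2$-jet of $g_\ep-h_p'$ at $p$ is $O_2(R^{2a})$;
\item[(ii)] $\displaystyle\Ric(g_\ep)\geq\kappa g_\ep
+c\sum_{j\in J}\ep^aR_j^{-2-a}N_j-CE\,g_\ep$ at $p$.
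\end{itemize}
\end{prop}

\begin{proof}
The metrics $e_\ep$ of~(\ref{eq:ref}) attached to different charts are
uniformly equivalent. This follows from
$dz_k'=e^{\varphi_k}(dz_k+z_k\,d\varphi_k)$ and
$|z_k|R_k^{1-1/\beta_k}\leq C$. By compactness, the same holds for the
translates of our charts by $\Gamma$. On $\{r\leq5\ep\}$ we have
$R\asymp\ep$. In this region the changes between $\xi$-coordinates, and the
elements of $\Gamma$, are therefore uniformly bi-Lipschitz holomorphic maps.
By Cauchy's estimates, all their derivatives are bounded on boxes of a fixed
smaller size.

Take a maximal $c\ep$-separated set of points $q$ in $\{r\leq5\ep\}$, with $c$
small, for a metric uniformly equivalent to the $e_\ep$. It yields a partition
of unity $\{\chi_q\}$ on this region with bounded overlap, such that $\chi_q$
is supported in $\frac12B_q$ and $\chi_q=O_\infty(1)$. Let $g''$ be the
average over $\Gamma$ of $\sum_q\chi_qh_q'$.

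Suppose that $r(p)\leq3\ep$. On a box of fixed size around $p$ we have
$g''-h_p'=O_4(1)$. Each $h_q'$ is within $O_0(\ep^{4a})$ of the invariant
tensor $g'$ off $D$, so also $g''-h_p'=O_0(\ep^{4a})$. The interpolation
inequality $\|T\|_{C^2}^2\leq C\|T\|_{C^0}\|T\|_{C^4}$ gives
\begin{equation} \label{eq:g''}
g''-h_p'=O_2(\ep^{2a})\,.
\end{equation}

Choose a smooth function $\chi_0:[0,\infty)\to[0,1]$, equal to $0$ on $[0,2]$
and to $1$ on $[3,\infty)$, and set
$$
\chi=\prod_j\chi_0(r_j/\ep)\,,\qquad g_\ep=\chi g'+(1-\chi)g''\,.
$$
Note that $\chi=O_\infty(1)$. When $r(p)\geq\ep$, Lemmas~\ref{lem:model}
and~\ref{lem:g'} give $g'-h_p'=O_2(R^{4a})$. Together with~(\ref{eq:g''}),
this proves (i). In particular $g_\ep$ is positive definite on
$\{R\leq R_\ast\}$ if $R_\ast$ is small. It is positive definite elsewhere
because $S\to I$ there as $\ep\to0$.

To prove (ii), observe that $h_p'$ is a product metric. By Lemma~\ref{lem:2d},
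$$
\Ric(h_p')\geq c\sum_{j\in J}\ep^aR_j^{-2-a}N_j\quad\text{at }p\,.
$$
The Ricci tensor is scale invariant and is a smooth function of the $2$-jet of
the metric. All the rescaled $2$-jets used below lie in a fixed compact convex
set of jets of metrics.

If $r(p)\leq3\ep$, then $E\asymp\ep^{2a-2}$. By (i) we have
$|\Ric(g_\ep)-\Ric(h_p')|\leq CE\,g_\ep$, and also $|\kappa|\leq CE$. This
gives (ii).

If $r(p)>3\ep$, then $g_\ep=g'$ near $p$. Put $T=g'-g$ and $T_p=h_p'-h_p$.
Since $h_p$ is flat,
$$
\Ric(g')-\Ric(g)-\Ric(h_p')
=\int_0^1\Big(D\Ric_{g+sT}(T)-D\Ric_{h_p+sT_p}(T_p)\Big)\,ds\,.
$$
We know that $g-h_p=O_2(R^{4a})$, $T_p=O_2(\eta)$ and
$T-T_p=O_2(\eta R^{4a})$. The integral is therefore bounded by
$C\eta R^{4a}|d\xi|^2\leq CE\,g_\ep$. Finally
$\Ric(g)\geq\kappa g\geq(\kappa-C\eta)g_\ep$ and $\eta\leq E$, so (ii) holds
in this case too.
\end{proof}

\subsection{The conformal correction} \label{ssec:conformal}

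The positive term in Proposition~\ref{prop:approx}(ii) acts only in the
directions normal to $D$. To control the error in the other directions we use
the smooth invariant function
$$
\psi=\ep^a\sum_{j=1}^dR_j^a\,.
$$

\begin{lem} \label{lem:psi}
At every point $p$ with $R(p)\leq R_\ast$, and with respect to $g_\ep$,
\begin{gather*}
\Hess\psi\geq-C\sum_{j\in J}\ep^aR_j^{a-2}N_j-CR^{2a}E\,g_\ep\,,\qquad
\Delta\psi\geq(c-CR^{2a})E\,,\\
|d\psi|^2\leq C\ep^aE\,,\qquad 0\leq\psi\leq CR^{2a}E\,.
\end{gather*}
\end{lem}

\begin{proof}
Let $\hat\psi=\ep^a\sum_{j\in J}\hat R_j^a$. By~(\ref{eq:inJ})
and~(\ref{eq:notJ}), the difference $\psi-\hat\psi$ is a constant plus
$O_2(\ep^aR^{1/2})$. Its gradient is therefore at most $C\ep^aR^{-1/2}$, and
its Hessian is at most $C\ep^aR^{-3/2}\leq CR^{2a}E$.

For $\hat\psi$ and the product metric $h_p'$, Lemma~\ref{lem:2d} gives
$$
\pm\Hess\hat\psi\leq C\sum_{j\in J}\ep^aR_j^{a-2}N_j\,,\qquad
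\Delta\hat\psi\geq cE\,,\qquad|d\hat\psi|\leq C\ep^aR^{a-1}\,.
$$
Here we used that $R_j=R$ for some $j\in J$. By
Proposition~\ref{prop:approx}(i), the metrics $g_\ep$ and $h_p'$ differ at $p$
by a relative error $CR^{2a}$, and their connections differ by at most
$CR^{2a-1}$. Passing to $g_\ep$ thus changes the Hessian and the Laplacian of
$\hat\psi$ by at most $CR^{2a}E$. This proves the first three estimates. The
last one follows from $\psi\leq C\ep^a=CR^{2-a}E$.
\end{proof}

For a constant $A\geq1$, put $\tilde g_\ep=e^{-2A\psi}g_\ep$. The formula for
a conformal change~\cite[1.159]{Bes} reads
$$
\Ric(\tilde g_\ep)=\Ric(g_\ep)+(2n-2)\big(A\Hess\psi+A^2d\psi\otimes d\psi\big)
+\big(A\Delta\psi-(2n-2)A^2|d\psi|^2\big)g_\ep\,,
$$
where $\Delta$ is the trace of the Hessian. Also
$\kappa\tilde g_\ep\leq(\kappa+2|\kappa|A\psi)g_\ep$. Combining this with
Proposition~\ref{prop:approx}(ii) and Lemma~\ref{lem:psi}, we find on
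$\{R\leq R_\ast\}$ that
\begin{equation} \label{eq:final}
\begin{split}
\Ric(\tilde g_\ep)-\kappa\tilde g_\ep\ \geq\
&\sum_{j\in J}\big(c-CAR_j^{2a}\big)\,\ep^aR_j^{-2-a}N_j\\
&+\big(cA-C-CAR^{2a}-CA^2\ep^a\big)\,E\,g_\ep\,,
\end{split}
\end{equation}
with $c$ and $C$ independent of $A$ and $\ep$. Recall that
$R_j^{2a}\leq R^a$ for $j\in J$.

We now fix the constants, in the following order. First choose $A$ with
$cA\geq C+3$. Then choose $R_0\leq R_\ast$ with $CAR_0^a\leq\min\{c,1\}$. As
soon as $CA^2\ep^a\leq1$, inequality~(\ref{eq:final}) gives
$$
\Ric(\tilde g_\ep)-\kappa\tilde g_\ep\geq E\,g_\ep>0
\qquad\text{on }\{R\leq R_0\}\,.
$$
On compact subsets of $X\setminus D$ we have $S\to I$ and $\psi\to0$ smoothly
as $\ep\to0$, and so $\tilde g_\ep\to g$ smoothly. For small $\ep$, the set
$\{R\geq R_0\}$ lies in the fixed compact set $\{r\geq R_0/2\}$, on which
$\Ric(g)>\kappa g$. Hence $\Ric(\tilde g_\ep)>\kappa\tilde g_\ep$ there as
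well, once $\ep$ is small enough. This proves Theorem~\ref{thm1}.

\section{Toric and moment-angle manifolds} \label{sec:toric}

In this section we deduce Theorems~\ref{thm2} and~\ref{thm3} from the orbifold
metrics of \S\ref{ssec:labels}.

\subsection{Toric manifolds}

Let $X$ be the smooth projective toric variety of a Delzant polytope $P$, and
let $D$ be its toric boundary. By Lemma~\ref{lem:labels} we may assume,
without changing the fan, that $P$ has a monotone labeling with all
$m_j\geq2$. Proposition~\ref{prop:fano} and Remark~\ref{rem:orb} then give a
$\T^n$-invariant conical K\"ahler metric on $X$, with angles $2\pi/m_j$ and
with positive Ricci curvature on $X\setminus D$. Theorem~\ref{thm1}, with
$\kappa=0$ and $\Gamma=\T^n$, gives the required smooth metric.

By Delzant's theorem (see~\cite{LeTo}), every compact symplectic toric
manifold is equivariantly diffeomorphic to such an $X$. This proves
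Theorem~\ref{thm2}.

\subsection{Moment-angle manifolds}

Since $P$ is simple, the equations~(\ref{eq:ZP}) are transverse. The
equivariant diffeomorphism type of $Z_P$ is therefore unchanged by a small
perturbation of the $\ell_j$. It is also unchanged by affine transformations
of $P$ and by positive rescalings of the $\ell_j$. By Lemma~\ref{lem:labels}
we may assume that $P$ is a monotone labeled polytope. Let $g_B$ be the metric
on $B=M_P=Z_P/K$ given by Proposition~\ref{prop:fano}.

We lift $g_B$ as in~\cite{GPT}, giving the details because $B$ is an orbifold.
Choose a basis $Y_\mu$ of the Lie algebra of $K$ and a $\T^d$-invariant
connection form $(\Theta^\mu)$ on $Z_P$. Hodge theory is valid on
$B$~\cite{Bai}. After adding invariant basic $1$-forms, we may thus assume
that the curvature forms $F^\mu=d\Theta^\mu$ are harmonic.

These forms are linearly independent over $\R$. Otherwise some combination of
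the $\Theta^\mu$ would be a closed, nowhere vanishing $1$-form on $Z_P$, which
is compact and simply connected~\cite{BuPa}. Define
$$
Q^{\mu\nu}=\sum_{k,l}F^\mu(e_k,e_l)\,F^\nu(e_k,e_l)\,,
$$
where $(e_k)$ is an orthonormal frame of $B$. The average $\ov Q$ of this
matrix over $B$ is then positive definite. Let $\Psi$ be the symmetric matrix
of invariant functions, with mean zero, that solves
$\Delta\Psi=\frac12(Q-\ov Q)$. For small $t>0$ consider the invariant metric
$$
g_t=g_B+\sum_{\mu,\nu}H_{\mu\nu}\,\Theta^\mu\Theta^\nu\,,\qquad
H=t^2(I+t^2\Psi)\,.
$$

Put $v=\sqrt{\det H}$. The standard formulas for a metric of this form
(see~\cite[Ch.~9]{Bes}) are, with summation over repeated indices,
\begin{align*}
\Ric(Y_\mu,Y_\nu)&=\Big(\tfrac14HQH
-\tfrac1{2v}\,H\operatorname{div}(vH^{-1}\nabla H)\Big)_{\mu\nu}\,,\\
\Ric(Y_\mu,e_k)&=\tfrac1{2v}\,\nabla_l\big(vH_{\mu\nu}F^\nu_{kl}\big)\,,\\
\Ric(e_k,e_l)&=\Ric(g_B)_{kl}-\tfrac12H_{\mu\nu}F^\mu_{ki}F^\nu_{li}
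-\nabla_k\nabla_l\log v
-\tfrac14\operatorname{tr}\big(H^{-1}\nabla_kH\,H^{-1}\nabla_lH\big)\,.
\end{align*}
These identities are local, so they hold in orbifold charts. The $F^\mu$ are
coclosed, and $\frac14Q-\frac12\Delta\Psi=\frac14\ov Q$. In the frame
$(e_k,\,t^{-1}Y_\mu)$ we therefore have
$$
\Ric(g_t)=
\begin{bmatrix}
\Ric(g_B)+O(t^2) & O(t^3)\\[2pt]
O(t^3) & \frac14t^2\,\ov Q+O(t^4)
\end{bmatrix}.
$$
This matrix is positive definite for small $t$, which proves
Theorem~\ref{thm3}.

\section{Log Fano manifolds} \label{sec:logfano}

In this section the orbifold Calabi--Yau theorem is replaced by its conical
version. The existence statement below is due to Ko{\l}odziej~\cite{Kol}, and
the regularity to Guenancia and P\u{a}un~\cite[Theorems A and B]{GuPa}.

\begin{thm}[Ko{\l}odziej, Guenancia--P\u{a}un] \label{thm:GP}
Let $(X,\om_0)$ be a compact K\"ahler manifold, $D=\sum_jD_j$ a simple normal
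crossing divisor, and $\beta_j\in(0,1)$. Let $dV$ be a smooth volume form such
that the two sides of
$$
(\om_0+i\p\ov{\p}\varphi)^n=\prod_j|s_j|^{2\beta_j-2}\,dV
$$
have the same total mass. Then this equation has a bounded
$\om_0$-plurisubharmonic solution $\varphi$, which is smooth on
$X\setminus D$. In adapted charts, $\om=\om_0+i\p\ov{\p}\varphi$ is uniformly
equivalent to $i\sum\vt_k\wedge\ov{\vt}_k$. Moreover $\varphi$ is of class
$C^{2,\alpha,\beta}$ for some $\alpha>0$. In particular, the coefficients of
$\om$ with respect to $\vt_k\wedge\ov{\vt}_l$ are H\"older continuous.
\end{thm}

Under the hypothesis of Theorem~\ref{thm4}, choose a K\"ahler form $\om_0$ in
the class $2\pi\big(c_1(X)-\sum_j(1-\beta_j)[D_j]\big)$. By the
$\p\ov{\p}$-lemma there is a smooth volume form $dV$ with
$$
-i\p\ov{\p}\log dV+\sum_j(1-\beta_j)\,i\p\ov{\p}\log|s_j|^2=\om_0
\qquad\text{on }X\setminus D\,,
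$$
and we scale it as in Theorem~\ref{thm:GP}. The resulting form $\om$ has
$\Ric(\om)=\om_0>0$ on $X\setminus D$. Since $dz_k=|z_k|^{1-\beta_k}\vt_k$,
the smooth form $\om_0$ satisfies Definition~\ref{def:conical}(2). Hence $\om$
is conical, and Theorem~\ref{thm1} with $\kappa=0$ proves Theorem~\ref{thm4}.

It remains to prove Corollary~\ref{cor1}.

In case (i), ampleness is an open condition, so there is an ample divisor
$\sum_ja_jD_j$ with all $a_j>0$. Take $\beta_j=\lambda a_j$, with $\lambda>0$
small. Then
$$
-K_X-\sum_j(1-\beta_j)D_j=-(K_X+D)+\lambda\sum_ja_jD_j
$$
is ample, and Theorem~\ref{thm4} applies. A Bott--Samelson variety is a tower
of $\mathbb{CP}^1$-bundles with sections, and its boundary $D$ consists of the
pull-backs of these sections. By induction on the tower, $D$ supports an
effective ample divisor. Moreover, $-(K_X+D)$ is the pull-back of an ample
bundle on the flag variety~\cite[\S2.2]{BrKu}, and so it is nef.

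In case (ii), write the polytope as $\{\langle x,\mu_j\rangle+\beta_j\geq0\}$,
dilated so that all these affine functions are less than $1$ on it. The
K\"ahler class
$$
\Omega=\sum_j\beta_j[D_j]=c_1(X)-\sum_j(1-\beta_j)[D_j]
$$
is unchanged by translations of the polytope. Placing the origin in the
interior and close to the first facet, we get all $\beta_j\in(0,1)$, with
$\beta_1$ as small as we like. Let $\pi:\tilde X\to X$ be the blow-up along
$Y$, with exceptional divisor $F$. By transversality, the strict transforms
$\tilde D_j$ have simple normal crossings, and
$$
c_1(\tilde X)-\sum_j(1-\beta_j)[\tilde D_j]=\pi^\ast\Omega-\beta_1[F]\,.
$$
This class is K\"ahler for small $\beta_1$, so Theorem~\ref{thm4} applies
again.

In case (iii), the manifold is diffeomorphic to the result of $k$ successive
blow-ups of $X$ at torus fixed points. That is again a projective toric
manifold, and Theorem~\ref{thm2} applies.

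\begin{thebibliography}{99}

\bibitem{Abr} M.~Abreu, \emph{K\"ahler metrics on toric orbifolds},
J. Differential Geom. {\bf 58} (2001).

\bibitem{Aub} T.~Aubin, \emph{M\'etriques riemanniennes et courbure},
J. Differential Geom. {\bf 4} (1970).

\bibitem{Bai} W.~Baily, \emph{The decomposition theorem for V-manifolds},
Amer. J. Math. {\bf 78} (1956).

\bibitem{BaM1} Ya.~Bazaikin and I.~Matvienko, \emph{On four-dimensional
$T^2$-manifolds of positive Ricci curvature}, Siberian Math. J. {\bf 48}
(2007).

\bibitem{BaM2} Ya.~Bazaikin and I.~Matvienko, \emph{On the moment-angle
manifolds of positive Ricci curvature}, Siberian Math. J. {\bf 52} (2011).

\bibitem{Bes} A.~Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{BoMe} F.~Bosio and L.~Meersseman, \emph{Real quadrics in $\C^n$,
complex manifolds and convex polytopes}, Acta Math. {\bf 197} (2006).

\bibitem{BrKu} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in
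geometry and representation theory}, Birkh\"auser, 2005.

\bibitem{BuPa} V.~Buchstaber and T.~Panov, \emph{Toric topology},
Amer. Math. Soc., 2015.

\bibitem{Bur} B.~Burdick, \emph{Ricci-positive metrics on connected sums of
projective spaces}, Differential Geom. Appl. {\bf 62} (2019).

\bibitem{CDS} X.~Chen, S.~Donaldson and S.~Sun, \emph{K\"ahler--Einstein
metrics on Fano manifolds. I}, J. Amer. Math. Soc. {\bf 28} (2015).

\bibitem{CoGa} D.~Corro and F.~Galaz-Garc\'{\i}a, \emph{Positive Ricci
curvature on simply-connected manifolds with cohomogeneity-two torus actions},
Proc. Amer. Math. Soc. {\bf 148} (2020).

\bibitem{Dat} V.~Datar, \emph{On convexity of the regular set of conical
K\"ahler--Einstein metrics}, Math. Res. Lett. {\bf 23} (2016).

\bibitem{Ehr} P.~Ehrlich, \emph{Metric deformations of curvature. I},
Geom. Dedicata {\bf 5} (1976).

\bibitem{GPT} P.~Gilkey, J.~Park and W.~Tuschmann, \emph{Invariant metrics of
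positive Ricci curvature on principal bundles}, Math. Z. {\bf 227} (1998).

\bibitem{GuPa} H.~Guenancia and M.~P\u{a}un, \emph{Conic singularities metrics
with prescribed Ricci curvature: general cone angles along normal crossing
divisors}, J. Differential Geom. {\bf 103} (2016).

\bibitem{Gui} V.~Guillemin, \emph{Kaehler structures on toric varieties},
J. Differential Geom. {\bf 40} (1994).

\bibitem{Joy} D.~Joyce, \emph{Compact manifolds with special holonomy},
Oxford Univ. Press, 2000.

\bibitem{Kol} S.~Ko{\l}odziej, \emph{The complex Monge--Amp\`ere equation},
Acta Math. {\bf 180} (1998).

\bibitem{Leg} E.~Legendre, \emph{Toric K\"ahler--Einstein metrics and convex
compact polytopes}, J. Geom. Anal. {\bf 26} (2016).

\bibitem{LeTo} E.~Lerman and S.~Tolman, \emph{Hamiltonian torus actions on
symplectic orbifolds and toric varieties}, Trans. Amer. Math. Soc. {\bf 349}
(1997).

\bibitem{Nash} J.~Nash, \emph{Positive Ricci curvature on fibre bundles},
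J. Differential Geom. {\bf 14} (1979).

\bibitem{Per} G.~Perelman, \emph{Construction of manifolds of positive Ricci
curvature with big volume and large Betti numbers}, in Comparison geometry,
MSRI Publ. {\bf 30}, 1997.

\bibitem{ReWr} P.~Reiser and D.~Wraith, \emph{Positive Ricci curvature on
connected sums of fibre bundles}, preprint, 2024.

\bibitem{ShYa} J.-P.~Sha and D.~Yang, \emph{Positive Ricci curvature on
compact simply connected $4$-manifolds}, Proc. Sympos. Pure Math. {\bf 54},
Part 3, 1993.

\bibitem{Shen} L.~Shen, \emph{Smooth approximation of conic K\"ahler metric
with lower Ricci curvature bound}, Pacific J. Math. {\bf 284} (2016).

\bibitem{Tian} G.~Tian, \emph{K-stability and K\"ahler--Einstein metrics},
Comm. Pure Appl. Math. {\bf 68} (2015).

\bibitem{Wie} M.~Wiemeler, \emph{Circle actions and scalar curvature},
Trans. Amer. Math. Soc. {\bf 368} (2016).

\bibitem{Yau} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler
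manifold and the complex Monge--Amp\`ere equation. I},
Comm. Pure Appl. Math. {\bf 31} (1978).

\bibitem{Zhou} S.~Zhou, \emph{A family of $4$-manifolds with nonnegative Ricci
curvature and prescribed asymptotic cone}, preprint, 2024.

\end{thebibliography}

\end{document}
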